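\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\D}{\mathrm d}
\newcommand{\la}{\lessapprox}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Minimax Mixing Time of Metropolized Hamiltonian Monte Carlo\\ under a Lipschitz Gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines, up to logarithmic factors, the gradient complexity of Metropolized Hamiltonian Monte Carlo (HMC) with the standard leapfrog integrator when the potential is only assumed to have a Lipschitz gradient. For every such target in $\R^d$ satisfying a Poincar\'e inequality with condition number $\kappa$, we prove that HMC mixes from a warm start in $\tilde O(\kappa d^{1/3})$ gradient evaluations, with polylogarithmic dependence on the warmness and the accuracy. No convexity, product structure or continuity of the Hessian is needed. The best previous bound without higher derivatives was $\tilde O(\kappa d^{1/2})$, obtained with a single leapfrog step. The proof writes the energy error as a time average and analyzes it through a discrete Poisson equation for the Hamiltonian flow, whose resonant part is controlled by a dimension-free velocity averaging estimate. In addition, a matching lower bound holds for every step size and every number of leapfrog steps, so the classical $d^{1/4}$ law does not extend to this class.
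\end{abstract}

\section{Introduction}

Hamiltonian Monte Carlo (HMC) \cite{duane,neal} is among the most widely used algorithms for sampling a smooth density in high dimension. It proposes a move by integrating Newton's equations with the leapfrog scheme, and accepts or rejects the move according to the energy error of the integrator. Its reputation rests largely on the $d^{1/4}$ law: for smooth product targets, a step size of order $d^{-1/4}$ keeps the energy error bounded \cite{beskos}.

The complexity of sampling, however, is usually measured on the class of potentials with a Lipschitz gradient and no further regularity. On this class the Metropolis-adjusted Langevin algorithm (MALA), which is HMC with one leapfrog step, is well understood. For strongly log-concave targets with condition number $\kappa$, its worst-case cost from a warm start is $\tilde\Theta(\kappa d^{1/2})$ \cite{chewi,wu}. Chen, Gatmiry and Jiang \cite{cgj} asked when several leapfrog steps provably do better, and showed that they do if the Hessian is Lipschitz in the Frobenius norm. To our knowledge, the question has remained open for the standard class.

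The problem can be stated precisely. Let $\pi\propto e^{-U}$ on $\R^d$, and call a law $\nu$ \emph{$M$-warm} if $\nu\le M\pi$. Running $N$ iterations of HMC with $n$ leapfrog steps of size $h$ costs $O(Nn)$ gradient evaluations. We seek the smallest cost that some choice of $(h,n)$ guarantees for all targets in the class and all warm starts.

Two obstacles arise. The first is the \emph{energy error}. With a bounded but rough Hessian, one leapfrog step can produce an error of size $h^2\sqrt d$. Adding these errors over a unit time forces $h\lesssim d^{-1/2}$, which gains nothing over MALA. One must show that they cancel like independent variables, although the trajectory is deterministic and the coordinates interact arbitrarily. The second obstacle is the \emph{overlap of proposals}. The usual conductance argument compares proposal densities from nearby points, and the Jacobian determinants in this comparison call for a third derivative of $U$.

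\subsection{Our contributions}

Our starting point is the discrete Poisson equation framework of Lu, Ye and Zhou \cite{lyz}, developed for time averages of stochastic gradient Langevin samplers. We adapt it to the frictionless Hamiltonian flow and obtain the following results.
\begin{itemize}
\item If $dh^3\le1$, the leapfrog energy error over a polylogarithmically small time $T$ is $\tilde O(\sqrt T)$ with high probability (Theorem~\ref{thm:energy}). This is the main technical result.
\item Metropolized HMC mixes from a warm start in $\tilde O(\kappa d^{1/3})$ gradient evaluations under only a Lipschitz gradient and a Poincar\'e inequality (Theorem~\ref{thm:upper}). The proof does not use the overlap of proposals.
\item Every choice of $(h,n)$ costs $\tilde\Omega(\kappa d^{1/3})$ on some strongly log-concave target (Theorem~\ref{thm:lower}), so the upper bound is sharp in both $\kappa$ and $d$.
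\end{itemize}

\subsection{Related works}

Table~\ref{tab} collects bounds for Metropolized HMC. The earlier bounds with exponent below $1/2$ require higher derivatives. The same holds for the warm starts constructed in \cite{zac} and the mixing bounds in \cite{ober}. Bou-Rabee \cite{br} improves the dependence on $\kappa$ by randomizing $n$, and shows that without Hessian regularity the cost can still be of order $\kappa^{2/3}$.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\toprule
Reference & Additional regularity & Result\\
\midrule
Beskos et al.\ \cite{beskos} & smooth product target & $d^{1/4}$ (acceptance scaling)\\
Chen et al.\ \cite{cdwy} & Lipschitz Hessian & $\kappa d^{11/12}$\\
Chen, Gatmiry and Jiang \cite{cgj} & Frobenius-Lipschitz Hessian & $\kappa d^{1/4}$\\
Bou-Rabee \cite{br} (random $n$) & $L_H$-Lipschitz Hessian & $\sqrt{\kappa d}+\sqrt{L_H}(\kappa d)^{3/4}$\\
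\midrule
Wu, Schmidler and Chen \cite{wu} ($n=1$) & none & $\kappa d^{1/2}$\\
Theorems~\ref{thm:upper} and \ref{thm:lower} \textbf{(this paper)} & none & $\kappa d^{1/3}$, sharp\\
\bottomrule
\end{tabular}
\caption{Gradient complexity of Metropolized HMC with a $1$-Lipschitz gradient, omitting logarithms. In the second and third rows the Hessian Lipschitz constant is treated as a constant.}
\label{tab}
\end{table}

Poisson equations are a classical tool for numerical time averages \cite{mst}, and \cite{lyz} combines the discrete version with local error analysis. Discrete Poisson correctors and negative Sobolev estimates have since removed third derivatives from Wasserstein bounds for \emph{unadjusted} Langevin schemes \cite{pw,cclz}. In particular, \cite{cclz} reaches $d^{1/4}$ with polynomial dependence on the accuracy. A Wasserstein bound does not control the density ratio in a Metropolis test, and Theorem~\ref{thm:lower} shows that the exponent here is different. Other, specially designed algorithms have query complexity $\tilde O(d^{1/5})$ \cite{cloud} and even $d^{o(1)}$ \cite{openai} at bounded condition number. Our results concern HMC itself and do not improve those bounds.

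Several known ideas enter the proofs. Velocity averaging comes from kinetic theory \cite{glps}; commutator proofs for free transport are given in \cite{jlt,al}. Tail bounds by integration by parts follow \cite{chatterjee,nv}. An induction on the approximate invariance of the leapfrog trajectory appears in \cite{cgj}. Weak Poincar\'e inequalities for Markov chains are developed in \cite{alpw}, and offsetting a position shift by a velocity shift is the coupling idea of \cite{bez}. The lower bound combines oscillatory potentials as in \cite{chewi,wu} with resonant Gaussians as in \cite{lst}.

Section~\ref{sec:pre} sets up the algorithm and the Poisson equation. Section~\ref{sec:energy} bounds the energy error, Section~\ref{sec:mix} gives the upper and lower bounds on the mixing time, and Section~\ref{sec:conc} concludes. Complete proofs are in the appendices.

\section{Preliminaries and methodology}\label{sec:pre}

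\subsection{Notations and assumptions}

Write $z=(x,v)$, $H(z)=U(x)+\frac12|v|^2$ and $\mu=\pi\otimes\mathcal N(0,I_d)\propto e^{-H}$. The symbols $\E$, $\Pp$ and $\|\cdot\|_p$ refer to $z\sim\mu$, while $\|\cdot\|$ and $\ip\cdot\cdot$ refer to $L^2(\mu)$. We use $|\cdot|$ for Euclidean and Frobenius norms. For matrices, $O(\cdot)$ is in the operator norm. The adjoints of the gradients in $L^2(\mu)$ are
\[
\nabla_x^*u=\nabla U\cdot u-\operatorname{div}_xu,\qquad \nabla_v^*u=v\cdot u-\operatorname{div}_vu .
\]
Let $\Lambda=\nabla_x^*\nabla_x$, let $P_t=e^{-t\Lambda}$ be the overdamped Langevin semigroup acting on $x$, and set $\|f\|_{(\alpha)}=\|(1+\Lambda)^{\alpha/2}f\|$. A function \emph{has degree at most $m$} if it is a polynomial in $v$ of degree at most $m$, with coefficients depending on $x$.

\paragraph{Assumption (L).} \emph{The gradient $\nabla U$ is $1$-Lipschitz.}

\paragraph{Assumption (PI).} \emph{For some $\kappa\ge1$, $\Var_\pi f\le\kappa\|\nabla f\|^2$ for all smooth $f$ on $\R^d$.}

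\medskip
An $L$-Lipschitz gradient and a Poincar\'e constant $C_P$ reduce to this case, with $\kappa=LC_P$, after multiplying $x$ and $h$ by $\sqrt L$. For $m$-strongly convex $U$ one may take $\kappa=L/m$. The upper bounds use the following parameters, where $p$ is of the order of the logarithm of the inverse failure probability.

\paragraph{Assumption (S).} \emph{The step size $h$ and the integers $n\ge1$, $p\ge2$ satisfy}
\[
dh^3\le1,\qquad T:=nh\le p^{-C_0},\qquad p\ge C_0\log^2(1/h).
\]

Here $C_0$ is a sufficiently large absolute constant. The letters $c,C$ denote positive absolute constants. Except in Theorem~\ref{thm:upper} and its proof, they are independent of $C_0$. We write $A\la B$ for $A\le p^CB$. Thus, under (S), any quantity that is $\la\sqrt T$ is as small as we wish.

In Sections~\ref{sec:stab} and~\ref{sec:cons} we also take $U$ smooth, with bounded derivatives of each order $\ge2$. No constant depends on the higher derivatives, and Appendix~\ref{app:pre} removes this restriction from the main theorems.

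\subsection{Hamiltonian dynamics and Metropolized HMC}

The Hamiltonian flow $z_t=(x_t,v_t)=\Phi_tz$ solves $\dot x_t=v_t$, $\dot v_t=-\nabla U(x_t)$. It preserves $\mu$ and has the antisymmetric generator
\[
\cL=v\cdot\nabla_x-\nabla U\cdot\nabla_v=\nabla_v^*\nabla_x-\nabla_x^*\nabla_v .
\]
The leapfrog trajectory $Z_k=(X_k,V_k)=\Psi^kz$ is defined by
\[
X_{k+1}=X_k+hV_k-\tfrac{h^2}2\nabla U(X_k),\qquad V_{k+1}=V_k-\tfrac h2\big(\nabla U(X_k)+\nabla U(X_{k+1})\big),
\]
and its energy error is $\ell_k=H(Z_k)-H(z)$. The map $\Psi^k$ followed by a velocity flip is a volume-preserving involution that changes the sign of $\ell_k$. Consequently
\begin{equation}\label{eq:rev}
\E[e^{-\ell_k}g(Z_k)]=\E[g],\qquad \E[e^{-\ell_k}1_{\{\ell_k<-1\}}]=\Pp(\ell_k>1).
\end{equation}

\paragraph{Algorithm 1 (lazy Metropolized HMC).} From $x$, stay put with probability $\frac12$. Otherwise draw $v\sim\mathcal N(0,I_d)$, compute $Z_n$, and move to $X_n$ with probability $\alpha=\min\{1,e^{-\ell_n}\}$.

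\medskip
The kernel $K$ of this chain is $\pi$-reversible, and
\[
\cE(f):=\tfrac12\E\big[\alpha\,(f(x)-f(X_n))^2\big]=2\ip f{(1-K)f}.
\]

\subsection{The discrete Poisson equation for the Hamiltonian flow}

Let $G=\cL U=v\cdot\nabla U$. The half-step velocity equals both $v-\frac h2\nabla U(x)$ and $V_1+\frac h2\nabla U(X_1)$. Equating the squared norms of these vectors gives
\begin{equation}\label{eq:onestep}
H\circ\Psi-H=(U-\tfrac h2G)\circ\Psi-(U-\tfrac h2G)-hG-\tfrac{h^2}8\big(|\nabla U(X_1)|^2-|\nabla U(x)|^2\big).
\end{equation}
Up to boundary terms, $\ell_n$ is therefore $-h\sum_{k<n}G(Z_k)$, a multiple of a time average along the numerical trajectory. The method of \cite{lyz} suggests solving
\begin{equation}\label{eq:poisson}
\frac{e^{h\cL}-1}h\,\phi=G,\qquad\text{formally}\qquad \phi=\frac{h\cL}{e^{h\cL}-1}\,U .
\end{equation}
Without friction the semigroup does not decay, and this multiplier has poles at the resonant frequencies $2\pi j/h$, $j\ne0$. We therefore solve \eqref{eq:poisson} only on polynomials in time.

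\begin{lemma}\label{lem:beta}
There is a signed measure $\beta$ on $[-2p^2,2p^2]$, of total variation at most $2$, with $\int\D\beta=1$, $\int s\,\beta(\D s)=-\frac12$, and $\int(q(s+1)-q(s))\,\beta(\D s)=q'(0)$ for all polynomials $q$ of degree at most $p$.
\end{lemma}

For $r>0$ define the approximate Poisson solution with step $r$ and the associated differences,
\[
\phi_r=\int U(x_{rs})\,\beta(\D s),\qquad D_r=\frac{\phi_r\circ\Phi_r-\phi_r}r,\qquad g_r=h(D_{r/2}-D_r).
\]
Put $a=3p^2$. By Lemma~\ref{lem:beta} and scaling,
\begin{equation}\label{eq:sigma}
g_r=\frac hr\,\sigma_r[U],\qquad\text{where}\quad\sigma_r[f]=\int f\circ\Phi_{rs}\,\sigma(\D s)
\end{equation}
and $\sigma$ is a signed measure on $[-a,a]$, independent of $r$, which has total variation at most $12$ and annihilates polynomials of degree at most $p$.

Let $J=\lceil\log_2(1/h)\rceil$, $\cS=\{2^{-j}h:0\le j<J\}\subset[h^2,h]$ and $r_*=2^{-J}h\le h^2$. Inserting $hG=hD_h+\sum_{r\in\cS}g_r+h(G-D_{r_*})$ in \eqref{eq:onestep} yields the decomposition
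\begin{equation}\label{eq:decomp}
H\circ\Psi-H=\Gamma\circ\Psi-\Gamma-\sum_{r\in\cS}g_r+\rho,
\end{equation}
where $\Gamma=U-\frac h2G-\phi_h$ and
\[
\rho=\phi_h\circ\Psi-\phi_h\circ\Phi_h-h(G-D_{r_*})-\tfrac{h^2}8\big(|\nabla U(X_1)|^2-|\nabla U(x)|^2\big).
\]
The term in $\Gamma$ telescopes, and the discretization error $\rho$ can be summed absolutely. The \emph{resonant terms} $g_r$ take the place of the martingale differences in \cite{lyz}. There is no fresh noise along the trajectory, so their cancellation needs a different argument.

\section{Energy error of the leapfrog integrator}\label{sec:energy}

The argument has a stability part and a consistency part. The first shows square-root cancellation in the sums of $\sigma_r[F]$ for every Lipschitz \emph{vector field} $F$. The second shows that the scalar $g_r$ is nearly the divergence of a field of this type. Its gradient is also nearly of this type, and one integration by parts combines the two facts.

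\subsection{Stability: Cancellation along trajectories}\label{sec:stab}

The source of cancellation is that integration along the flow gains half a derivative in $x$, with a constant independent of the dimension.

\begin{lemma}\label{lem:avg}
Under Assumptions (L) and (PI), let $t\le1$, let $g\in L^2([0,t];L^2(\mu))$ with each $g_s$ of degree at most $2$, and put $[g]_\alpha^2=\int_0^t\|g_s\|_{(\alpha)}^2\D s$. Then
\[
\Big\|\int_0^tg_s\circ\Phi_s\,\D s\Big\|^2\le C\,[g]_{-1}[g]_0 .
\]
\end{lemma}

Sums built from a Lipschitz field are Lipschitz functions of the initial state. This lets us pass from $L^2$ bounds to tail bounds, and from the exact flow to the leapfrog trajectory.

\begin{theorem}\label{thm:vec}
Under Assumptions (L), (PI) and (S), let $F:\R^d\to\R^d$ be smooth and $1$-Lipschitz. With probability at least $1-h^{-C}e^{-p}$, for all $1\le m\le n$ and $r\in\cS$,
\[
|Z_m-z_{mh}|+\Big|h\sum_{k<m}\sigma_r[F](Z_k)\Big|\la\sqrt{mh}.
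\]
\end{theorem}

At $h=d^{-1/3}$, the first term has the size $\tilde O(h^{3/2}\sqrt d)$ that is usually obtained by randomizing the integrator \cite{bm}. Both results are proved in Appendix~\ref{app:stab}.

\subsection{Consistency: Local error analysis}\label{sec:cons}

\begin{lemma}\label{lem:local}
Under Assumptions (L), (PI) and (S), for all $r\in\cS$,
\[
\|\Gamma\|_p+\|\Gamma\circ\Psi\|_p+\|g_r\|_p\la\sqrt h,\qquad\|\rho\|_p\la h .
\]
Moreover, there are a number $0<\tau\la r^2$ and a smooth $3$-Lipschitz field $W_r:\R^d\to\R^d$ such that
\[
\|g_r-\nabla_x^*u_r\|_p\la h,\qquad\text{where}\quad u_r=\frac{h\tau}r\,\sigma_r[W_r].
\]
\end{lemma}

Lemmas~\ref{lem:beta} and~\ref{lem:local} are proved in Appendix~\ref{app:local}.

\subsection{High-probability bound for the energy error}

\begin{theorem}\label{thm:energy}
Under Assumptions (L), (PI) and (S),
\[
\Pp\big(|\ell_n|>p^C\sqrt T\big)\le e^{-p/2}.
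\]
The constant $C$ is absolute; in particular it does not depend on $\kappa$.
\end{theorem}

\begin{proof}[Sketch of Proof]
By \eqref{eq:decomp} it suffices to bound $S=\sum_kg_r(Z_k)$. By \eqref{eq:rev}, the weighted sum $\sum_ke^{-\ell_k}(\nabla_x^*u_r)(Z_k)$ is exactly the $\mu$-divergence of a field $Y$. While the energy error is small, this sum is close to $S$, and Theorem~\ref{thm:vec} gives $|Y|\la r\sqrt T$ and $|\nabla S|\la\sqrt T/r$. The scale $r$ cancels in the product. Hence $\E[\chi(S)S]\approx\E[\chi'(S)\,Y\cdot\nabla S]$ with $|Y\cdot\nabla S|\la T$, as for a Gaussian variable of variance $\tilde O(T)$. An induction that doubles the trajectory length supplies the required smallness. The full proof is in Appendix~\ref{app:energy}.
\end{proof}

\section{Mixing time of Metropolized HMC}\label{sec:mix}

\subsection{Upper bound}

Instead of comparing proposal densities, we differentiate $\cE(P_tf)$ in $t$. This uses only the first variation of the leapfrog map and gives a weak Poincar\'e inequality.

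\begin{theorem}\label{thm:wpi}
Under Assumptions (L), (PI) and (S), every bounded measurable $f$ satisfies
\[
\Var_\pi f\le\frac{C\kappa}{T^2}\Big(\cE(f)+e^{-p/10}\|f\|_\infty^2\Big).
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
Under Assumptions (L) and (PI), let $\nu$ be $M$-warm and $0<\varepsilon\le\frac12$. For a sufficiently large absolute constant $C$, choose
\[
p=\big\lceil C\log^2(d\kappa M/\varepsilon)\big\rceil,\qquad T=p^{-C_0},\qquad n=\lceil Td^{1/3}\rceil,\qquad h=T/n .
\]
Then $\chi^2(\nu K^N\,\|\,\pi)\le\varepsilon^2$, and hence $\|\nu K^N-\pi\|_{\rm TV}\le\varepsilon$, for all $N\ge C\kappa T^{-2}\log(M/\varepsilon)$. The number of gradient evaluations needed is at most
\[
\kappa\,d^{1/3}\operatorname{polylog}(d\kappa M/\varepsilon).
\]
\end{theorem}

Both theorems are proved in Appendix~\ref{app:mix}.

\subsection{Lower bound}

\begin{theorem}\label{thm:lower}
There are absolute constants $\kappa_0,c>0$ with the following property. Let $\kappa_0\le\kappa\le e^{d/5}$. For every $h>0$ and $n\ge1$ there exist a smooth $U$ with $\kappa^{-1}I_d\preccurlyeq\nabla^2U\preccurlyeq I_d$ and a $2$-warm law $\nu$ such that
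\[
\|\nu K^N-\pi\|_{\rm TV}\le\frac1{10}\qquad\Longrightarrow\qquad Nn\ge c\,\kappa\Big(\frac d{\log(\kappa d)}\Big)^{1/3}.
\]
\end{theorem}

In the main case the Hessian oscillates on the scale $h$. The resonant terms are then nearly uncorrelated, and each oscillating coordinate has a mean square energy error of order $h^3T$. The proof is in Appendix~\ref{app:lower}.

\section{Conclusion}\label{sec:conc}

Under a Lipschitz gradient alone, the minimax gradient complexity of Metropolized HMC from a warm start is $\tilde\Theta(\kappa d^{1/3})$. In the worst case, several leapfrog steps are polynomially better than one, while the exponent $1/4$ requires more regularity. The discrete Poisson equation locates the difference in the frequencies that resonate with the step size.

The analysis has limitations. The powers of the logarithms are large, and we have not optimized them. The warm start cannot simply be dropped, in view of the cold-start lower bounds in \cite{lst}. Finally, Theorem~\ref{thm:lower} concerns a fixed pair $(h,n)$ and does not cover random or adaptive trajectory lengths.

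\appendix

\section{Preliminary estimates}\label{app:pre}

\subsection{Reduction to smooth potentials}

The convolution $U_\epsilon=U*\mathcal N(0,\epsilon I_d)$ satisfies (L) and has bounded derivatives of each order $\ge2$. Moreover $|U_\epsilon-U|\le\epsilon d/2$ and $|\nabla U_\epsilon-\nabla U|\le\sqrt{\epsilon d}$. So $U_\epsilon$ satisfies (PI) with constant $e^{\epsilon d}\kappa$, by the Holley--Stroock perturbation lemma. As $\epsilon\to0$, the Gibbs measures converge in total variation, and $Z_n$ and $\ell_n$ converge pointwise.

Theorem~\ref{thm:energy} passes to the limit by Fatou's lemma. Theorem~\ref{thm:wpi} passes to the limit for bounded continuous $f$. It extends to bounded measurable $f$ because $\cE$ and $\Var_\pi$ are continuous on $L^2(\pi)$. We therefore take $U$ smooth when proving these two theorems. By (PI), $\mu$ has exponential tails, which justifies integration by parts for functions of polynomial growth.

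\subsection{Flows and moments}

Let $R(z)=|v|+|\nabla U(x)|$. For $|s|\le1$ and $kh\le1$, Gr\"onwall's inequality gives the following facts. Both $R(z_s)$ and $R(Z_k)$ lie between $cR(z)$ and $CR(z)$. We have $|z_s-z|\le C|s|R$, and $\Phi_s$ is $C$-Lipschitz. The Jacobians $(\mathrm D\Psi^k)^{\pm1}$ are $O(1)$ and change by $O(h)$ from one step to the next. Finally,
\begin{equation}\label{eq:jac}
\partial_xx_s=I+O(s^2),\qquad\partial_vx_s=s\big(I+O(s^2)\big),
\end{equation}
and the same holds for $X_k$ with $s=kh$.

We use three moment bounds. Let $q\ge2$ and $|s|\le1$, and let $W$ be a $C$-Lipschitz field with $\|W\|_p\la\sqrt d$. Then
\begin{gather}
\|R\|_q\le C\sqrt{qd},\qquad\|\cL^2U\|_p\le Cp\sqrt d,\label{eq:mom}\\
\big\|W(x)\cdot(\nabla U(x_s)-\nabla U(x))\big\|_p\la|s|\sqrt d+s^2d.\label{eq:mom3}
\end{gather}
For the first, integration by parts gives $\E|\nabla U|^q\le(d+q-2)\E|\nabla U|^{q-2}$, and likewise for $v$.

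For the second, write $\cL^2U=(v^\top\nabla^2U\,v-\Delta U)-\Lambda U$. The first term is a centered Gaussian quadratic form, with $L^p$ norm at most $Cp\sqrt d$. For $|\epsilon|\le\frac12$, the change of variables $x\mapsto x+\epsilon\nabla U(x)$ gives
\[
1=\E\big[e^{U(x)-U(x+\epsilon\nabla U)}\det(I+\epsilon\nabla^2U)\big]\ge\E\exp\big(-\epsilon\Lambda U-\epsilon^2(R^2+d)\big).
\]
So the positive part of the last exponent has $L^p$ norm at most $p$. Taking $\epsilon=\pm1/(2\sqrt d)$ bounds $\|\Lambda U\|_p$.

For the third, the quantity equals $\int_0^sW(x_u)^\top\nabla^2U(x_u)v_u\,\D u+O(s^2R^2)$, and $v_u$ is standard Gaussian given $x_u$. By invariance of $\mu$, \eqref{eq:mom3} also holds with $W(x_s)$ in place of $W(x)$.

\subsection{Semigroup and Hermite estimates}

Let $0<t\le1$, and let $f$ take values in a Euclidean space. Since $\nabla^2U\succcurlyeq-I$, the first variation of the Langevin diffusion has operator norm at most $e^t$. Hence $P_t$ multiplies Lipschitz constants by at most $e^t$, and the first inequality in
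\begin{equation}\label{eq:be}
|\nabla P_tf|\le e^tP_t|\nabla f|,\qquad|\nabla P_tf|^2\le\frac CtP_t|f|^2
\end{equation}
holds. The second is the reverse local Poincar\'e inequality \cite[Theorem~4.7.2]{bgl}, summed over components. We deduce, also for vector-valued functions,
\begin{equation}\label{eq:smooth}
\|\nabla P_tf\|_p\le Ct^{-1/2}\|f\|_p,\qquad\|P_t\nabla_x^*u\|_p\le C\sqrt{p/t}\,\|u\|_p .
\end{equation}
The first bound is immediate. For the second we use an argument from \cite{stein}. Let $q=p/(p-1)\le2$ and $f_b=P_bf$. The Hessian of $y\mapsto|y|^q$ is at least $q(q-1)|y|^{q-2}I$. After regularizing at $y=0$, H\"older's inequality gives
\[
-\frac{\D}{\D b}\|f_b\|_q^q\ge(q-1)\E\big[|f_b|^{q-2}|\nabla f_b|^2\big]\ge(q-1)\|\nabla f_b\|_q^2\,\|f\|_q^{q-2}.
\]
Integrate over $[0,t]$ and use $\|\nabla f_t\|_q\le e\|\nabla f_b\|_q$. This gives $\|\nabla P_tf\|_q\le C\sqrt{p/t}\,\|f\|_q$, which is dual to the claim.

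Differentiating $\Lambda$ and taking adjoints gives
\begin{equation}\label{eq:comm}
[\nabla_x,\Lambda]=\nabla^2U\,\nabla_x,\qquad[\Lambda,\nabla_x^*]=\nabla_x^*\nabla^2U,\qquad[\cL,\Lambda]=\nabla_v^*\nabla^2U\,\nabla_x+\nabla_x^*\nabla^2U\,\nabla_v .
\end{equation}

Write $f=\sum_mf_m$ for the Hermite expansion in $v$, so that $\nabla_v^*\nabla_vf_m=mf_m$. The operator $\cB=\nabla_v^*\nabla_x$ raises the Hermite level by one, and $\cL=\cB-\cB^*$. Integrating by parts twice,
\begin{equation}\label{eq:boch}
\|\cB f_m\|^2=\|\nabla_xf_m\|^2+\gamma_m,\qquad\|\cB^*f_m\|^2=\ip{\nabla_vf_m}{\nabla^2U\,\nabla_vf_m}+\gamma_m,
\end{equation}
with the same term $\gamma_m=\sum_{i,j}\ip{\partial_{x_i}\partial_{v_j}f_m}{\partial_{x_j}\partial_{v_i}f_m}\le m\|\nabla_xf_m\|^2$ in both. In particular, for $f$ of degree at most $3$,
\begin{equation}\label{eq:Lbound}
\|\cB f\|+\|\cB^*f\|\le C\|f\|_{(1)},\qquad\|\cL f\|_{(-1)}\le C\|f\| .
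\end{equation}
The last bound follows by duality, testing against functions of degree at most $4$.

\section{Proofs for cancellation along trajectories}\label{app:stab}

\subsection{Velocity averaging}

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
We first prove the bound with $C[g]_{-1}^{3/2}[g]_1^{1/2}$ on the right. By density, let $g$ be smooth and compactly supported in $x$. After reversing time in $g$, the integral is $f(t)$, where $\dot f=\cL f+g$ and $f(0)=0$. All derivatives of $f$ grow polynomially, so the Hermite series below converge absolutely. Let $\Pi$ be the orthogonal projection onto degree at most $3$, and set $\Xi^2=\int_0^t\|\Pi f\|_{(1)}^2\D s$.

We have $\nabla_x\cL=\cL\nabla_x-\nabla^2U\,\nabla_v$ and $\nabla_v\cL=\cL\nabla_v+\nabla_x$. Since $\cL$ is antisymmetric and $g=\Pi g$,
\[
\frac{\D}{\D s}\|f\|^2\le2\|g\|_{(-1)}\|\Pi f\|_{(1)},\qquad\frac{\D}{\D s}\|\nabla f\|^2\le2\|\nabla f\|^2+C\|g\|_{(1)}\|\Pi f\|_{(1)},
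\]
where $\nabla=(\nabla_x,\nabla_v)$. Therefore
\begin{equation}\label{eq:en}
\sup_{s\le t}\|f\|^2\le2[g]_{-1}\Xi,\qquad\sup_{s\le t}\big(\|f\|^2+\|\nabla f\|^2\big)\le C[g]_1\Xi .
\end{equation}

To bound $\Xi$, put $w_m=(m+2)^{-1/2}$, $\bar w_m=\frac12(w_{m-1}+w_m)$ and
\[
\mathcal M=\sum_{m\ge0}w_m\ip{\cB f_m}{f_{m+1}} .
\]
By \eqref{eq:boch}, $|\mathcal M|\le\|\nabla_xf\|\|f\|$. Let $\xi_m=\cB f_{m-1}$, with $\xi_0=0$, and $\zeta_m=\cB^*f_{m+1}$. Then $\dot f_m$ is $\xi_m-\zeta_m$ plus the level-$m$ part of $g$, and $\dot{\mathcal M}=\sum_m\ip{\dot f_m}{w_{m-1}\xi_m+w_m\zeta_m}$. We have the identity
\[
\ip{\xi_m-\zeta_m}{w_{m-1}\xi_m+w_m\zeta_m}=\bar w_m\big(\|\xi_m\|^2-\|\zeta_m\|^2\big)+\tfrac12(w_{m-1}-w_m)\|\xi_m-\zeta_m\|^2 .
\]
Drop the last term, which is nonnegative, and regroup by $f_m$. For $m\ge1$, \eqref{eq:boch} and $m\bar w_{m-1}\le\sqrt m$ give
\[
\bar w_{m+1}\|\cB f_m\|^2-\bar w_{m-1}\|\cB^*f_m\|^2\ge\big((m+1)\bar w_{m+1}-m\bar w_{m-1}\big)\|\nabla_xf_m\|^2-\sqrt m\,\|f_m\|^2 .
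\]
The coefficient of $\|\nabla_xf_m\|^2$ is positive, because for $j\in\{1,2\}$
\[
(m+1)^2(m-1+j)-m^2(m+1+j)=(2j-1)m+j-1>0 .
\]
The level $m=0$ contributes $\bar w_1\|\nabla_xf_0\|^2$. Bounding the terms containing $g$ by \eqref{eq:Lbound}, we obtain
\[
\dot{\mathcal M}\ge c\|\nabla_x\Pi f\|^2-\|f\|\|\nabla_vf\|-C\|g\|\|\Pi f\|_{(1)} .
\]
Integrate this and use \eqref{eq:en} and $[g]_0^2\le[g]_{-1}[g]_1$. The result is $\Xi^2\le C([g]_{-1}[g]_1)^{1/2}\Xi$. By \eqref{eq:en} again, $\|f(t)\|^2\le C[g]_{-1}^{3/2}[g]_1^{1/2}$.

For general $g$, let $g^\omega$ be its spectral part on $\omega\le\sqrt{1+\Lambda}<2\omega$, for $\omega=1,2,4,\dots$. By the bound just proved, its contribution to the integral has norm at most
\[
C\omega^{-1/2}[g^\omega]_0\le C\min\big\{\omega^{1/2}[g]_{-1},\ \omega^{-1/2}[g]_0\big\}.
\]
The sum over $\omega$ is at most $C([g]_{-1}[g]_0)^{1/2}$.
\end{proof}

\subsection{Quadrature errors along the exact flow}

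\begin{lemma}\label{lem:exact}
In the setting of Theorem~\ref{thm:vec}, let $t\le c/p$. Let $\psi:\R\to\R$ vanish outside $[0,t]$, have total variation at most $t$, and satisfy $|\psi|\le h$ and $|\int_0^s\psi|\le h^2$ for all $s$. Then $Q=\int_0^t\psi(s)\,\D F(x_s)$ satisfies $\Pp(|Q|>2p\sqrt t)\le Ce^{-2p}$.
\end{lemma}

\begin{proof}
We first show that, for $g\in L^2(\mu)$ of degree at most $1$ and $s\le t$,
\begin{equation}\label{eq:L2}
\Big\|\int_0^s\psi(u)\,g\circ\Phi_u\,\D u\Big\|^2\le Ch^3t\,\|g\|^2 .
\end{equation}
Split $g=g_>+g_<$ spectrally at $\sqrt{1+\Lambda}=1/h$. For $g_>$, apply Lemma~\ref{lem:avg} and $\|g_>\|_{(-1)}\le h\|g\|$. For $g_<$, put $\bar\psi(u)=\int_0^u\psi$ and integrate by parts to get
\[
\bar\psi(s)\,g_<\circ\Phi_s-\int_0^s\bar\psi(u)\,(\cL g_<)\circ\Phi_u\,\D u .
\]
Here $\bar\psi(s)^2\le h^3t$. By \eqref{eq:Lbound}, $\|\cL g_<\|_{(-1)}\|\cL g_<\|\le C\|g\|^2/h$, so Lemma~\ref{lem:avg} bounds the last integral. This proves \eqref{eq:L2}.

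Since $Q=-\int F(x_s)\,\D\psi(s)$, it is $Ct$-Lipschitz in $z$. Let
\[
q(x)=\E\big[|Q|\,\big|\,x\big],\qquad\varphi=\min\{q/\sqrt t,\,p\},\qquad w=e^\varphi .
\]
Then $\varphi$ is $1$-Lipschitz. Put $I_s=\int_0^s\psi(u)\,(w\cL F)(z_u)\,\D u$. Apply \eqref{eq:L2} to each component, and use $|\nabla F|^2\le d\le h^{-3}$. This gives $\|I_s\|^2\le Ct\,\E w^2$. Also
\[
w(x)Q=\int_0^te^{\varphi(x)-\varphi(x_s)}\,\D I_s=e^{\varphi(x)-\varphi(x_t)}I_t+\int_0^te^{\varphi(x)-\varphi(x_s)}(\cL\varphi)(z_s)\,I_s\,\D s .
\]
On the event $\Omega=\{t\int_0^t(\cL\varphi)^2(z_s)\,\D s\le1\}$, the right side has norm at most $e|I_t|+e(t^{-1}\int_0^t|I_s|^2\D s)^{1/2}$. Hence $\E[w^2|Q|^21_\Omega]\le Ct\,\E w^2$.

Given $x$, $\cL\varphi=v\cdot\nabla\varphi$ is a centered Gaussian of variance at most $1$. Jensen's inequality in time and Markov's inequality give $\Pp(\Omega^c)\le\sqrt2\,e^{-1/(4t^2)}$. Since $|Q|\le ChtR$ and $1/h\le e^p$,
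\[
\E[w^2|Q|^21_{\Omega^c}]\le Ce^{2p}\,t^2h^{-1}e^{-1/(8t^2)}\le Ct .
\]
As $w\ge1$, we conclude that $\E[w^2q^2]\le C't\,\E w^2$ for an absolute constant $C'$. So at least half of $\E w^2$ comes from the set $\{q^2\le2C't\}$, on which $w\le C$. Thus $\E w^2\le C$ and $\Pp(q\ge p\sqrt t)\le Ce^{-2p}$. Finally, Gaussian concentration in $v$ gives $\Pp(|Q|>q+p\sqrt t)\le e^{-cp^2/t}\le e^{-2p}$.
\end{proof}

\subsection{Transfer to the leapfrog trajectory}

\begin{proof}[Proof of Theorem~\ref{thm:vec}]
Let $\mathcal T_k$ be the error of the trapezoidal rule with step $h$ for $\int_0^{kh}\nabla U(x_s)\,\D s$. It equals $\int_0^{kh}\psi\,\D\nabla U(x_s)$, where $\psi(s)=s-(j+\frac12)h$ on $[jh,(j+1)h)$. Lemma~\ref{lem:exact}, applied to $\psi/2$, gives $|\mathcal T_k|\la\sqrt{kh}$ with probability $1-Ce^{-2p}$. By \eqref{eq:mom}, $h^2R\la\sqrt h$ with probability $1-e^{-p}$.

The leapfrog velocity is the trapezoidal sum of the forces at the points $X_j$, and the exact flow satisfies the leapfrog position update up to $O(h^3R)$. Therefore
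\[
|Z_k-z_{kh}|\le Ch\sum_{j\le k}|Z_j-z_{jh}|+|\mathcal T_k|+Ch^2R,
\]
and Gr\"onwall's inequality gives $|Z_m-z_{mh}|\la\sqrt{mh}$.

Next, write $h\sum_{k<m}\sigma_r[F](z_{kh})=\int F(x_s)\,\lambda(\D s)=\int\psi\,\D F(x_s)$, where now $\psi(s)=-\lambda((-\infty,s])$. Because $\sigma$ annihilates affine functions, the $k$-th summand contributes to $\psi$ and to its primitive only on $[kh-ar,kh+ar]$. Hence $\psi$ is supported in $[-ah,(m+a)h]$, $|\psi|\le Cah$, its primitive is bounded by $Ca^2h^2$, and its total variation is at most $12mh$. Shift time, which preserves $\mu$, and apply Lemma~\ref{lem:exact} to $\psi/(Ca^2)$. The sum along the exact flow is then $\la\sqrt{mh}$ with probability $1-Ce^{-2p}$.

Since $\sigma_r[F]$ is $C$-Lipschitz, replacing $z_{kh}$ by $Z_k$ changes the sum by at most $Cmh\max_{k<m}|Z_k-z_{kh}|$. A union bound over $k$, $m$ and $r$ finishes the proof.
\end{proof}

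\section{Local error analysis}\label{app:local}

\begin{proof}[Proof of Lemma~\ref{lem:beta}]
Write $y/(e^y-1)=\sum_jb_jy^j$, so that $b_0=1$, $b_1=-\frac12$ and $|b_j|\le1$. For polynomials of degree at most $p$, Markov's inequality on $[-2p^2,2p^2]$ reads $\sup|q'|\le\frac12\sup|q|$. The functional $q\mapsto\sum_jb_jq^{(j)}(0)$ therefore has norm at most $2$. The Hahn--Banach and Riesz theorems represent it by a measure $\beta$. The last identity holds because $q(\cdot+1)-q=(e^{\D/\D s}-1)q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
We repeatedly use $h^2\sqrt d\le\sqrt h$ and $h^4d\le h$.

\emph{Step 1: size of the terms.} Each of $\Gamma$, $g_r$ and $G-D_{r_*}$ is a linear functional of $s\mapsto U(x_s)$ that vanishes on affine functions. Taylor's formula, invariance of $\mu$ and \eqref{eq:mom} give
\[
\|\Gamma\|_p\la h^2\sqrt d,\qquad\|g_r\|_p\la hr\sqrt d,\qquad\|G-D_{r_*}\|_p\la r_*\sqrt d\le1 .
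\]
Put $\Delta_u=\nabla U(x_u)-\nabla U(x)$. The local error $(e_x,e_v)=\Psi z-\Phi_hz$ is
\[
e_x=\int_0^h(h-u)\Delta_u\,\D u,\qquad e_v=\int_0^h\Delta_u\,\D u-\frac h2\Delta_h+O(h|e_x|).
\]
Thus $|e_x|+h|e_v|\le Ch^3R$, and \eqref{eq:mom3} gives $\|\nabla U\cdot e_x\|_p+h\|\nabla U\cdot e_v\|_p\la h$. For $|s|\le ah$, using \eqref{eq:jac} in the first line,
\begin{align*}
U(x_s(\Psi z))-U(x_s(\Phi_hz))&=\nabla U(x)\cdot(e_x+se_v)+O(a^2h^4R^2),\\
h(G\circ\Psi-G\circ\Phi_h)&=h\nabla U(x)\cdot e_v+O(h^4R^2),\\
h^2\big(|\nabla U(X_1)|^2-|\nabla U(x)|^2\big)&=2h^2\nabla U(x)\cdot\Delta_h+O(h^4R^2).
\end{align*}
Each line has $L^p$ norm $\la h$. Hence $\|\rho\|_p\la h$ and $\|\Gamma\circ\Psi-\Gamma\circ\Phi_h\|_p\la h$, which proves the first assertion.

\emph{Step 2: the smoothed potential does not resonate.} Let $\|\cdot\|_{p,2}$ be the norm of $L^p(\pi;L^2(\mathcal N(0,I_d)))$. On functions of degree at most $m$, the operators $\nabla_v$ and $\nabla_v^*$ have norm at most $\sqrt{m+1}$ for this norm, and Gaussian hypercontractivity gives $\|f\|_p\le p^{m/2}\|f\|_{p,2}$. Combine \eqref{eq:smooth} and \eqref{eq:comm} with $[\cL,P_t]=-\int_0^tP_{t-b}[\cL,\Lambda]P_b\,\D b$. For $f$ of degree at most $p$ and $t\le1$ this gives
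\[
\|P_t\cL P_tf\|_{p,2}\le Cp\,t^{-1/2}\|f\|_{p,2},\qquad\|[\cL,P_t]f\|_{p,2}\le Cp\sqrt t\,\|f\|_{p,2}.
\]
With this constant $C$, define $\theta$ by $Cp^{3/2}ar/\sqrt\theta=\frac14$, and put $\tau=2p\theta$. Then $\tau\la r^2$ and $\tau\le1$. Let
\[
G_0=G,\qquad G_{j+1}=P_\theta\cL P_\theta G_j,\qquad f_j=P_{\tau-2j\theta}G_j\quad(0\le j\le p).
\]
For $0\le j<p$ we have $\cL f_j=f_{j+1}+\epsilon_j$ with $\epsilon_j=[\cL,P_{\tau-(2j+1)\theta}]P_\theta G_j$. The function $G_j$ has degree at most $j+1$, and $\|G\|_{p,2}\la\sqrt d$. Therefore, uniformly in $j$,
\[
(ar)^j\|f_j\|_p\la4^{-j}\sqrt d,\qquad(ar)^j\|\epsilon_j\|_p\la4^{-j}r\sqrt d .
\]
Set also $f_{-1}=P_\tau U$ and $\epsilon_{-1}=\cL f_{-1}-f_0$. By \eqref{eq:comm}, $\epsilon_{-1}=-v\cdot\int_0^\tau P_{\tau-b}(\nabla^2U\,\nabla P_bU)\,\D b$, so \eqref{eq:be} gives $\|\epsilon_{-1}\|_p\la r^2\sqrt d$. Differentiating $\sum_{j=0}^p\frac{(s-u)^j}{j!}f_{j-1}\circ\Phi_u$ in $u$ yields
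\[
f_{-1}\circ\Phi_s=\sum_{j=0}^p\frac{s^j}{j!}f_{j-1}+\int_0^s\Big(\frac{(s-u)^p}{p!}f_p+\sum_{j=0}^p\frac{(s-u)^j}{j!}\epsilon_{j-1}\Big)\circ\Phi_u\,\D u .
\]
The measure $\sigma$ annihilates the polynomial part. Since $4^{-p}\le h^2$,
\begin{equation}\label{eq:band}
\|\sigma_r[P_\tau U]\|_p\la r(4^{-p}+r^2)\sqrt d\la r .
\end{equation}

\emph{Step 3: the remainder is a divergence.} Let $W_r=\tau^{-1}\int_0^\tau P_t\nabla U\,\D t$. This field is $3$-Lipschitz, and $\|W_r\|_p\la\sqrt d$. We have $U-P_\tau U=\int_0^\tau P_t\nabla_x^*\nabla U\,\D t$, and by \eqref{eq:comm},
\[
P_t\nabla_x^*\nabla U-\nabla_x^*P_t\nabla U=-\int_0^tP_{t-b}\nabla_x^*(\nabla^2U\,P_b\nabla U)\,\D b .
\]
So \eqref{eq:smooth} gives $\|U-P_\tau U-\tau\nabla_x^*W_r\|_p\la\tau^{3/2}\sqrt d\la r$. Together with \eqref{eq:sigma} and \eqref{eq:band}, this shows
\[
\big\|g_r-(h\tau/r)\,\sigma_r[\nabla_x^*W_r]\big\|_p\la h .
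\]
It remains to exchange $\sigma_r$ and $\nabla_x^*$. For $|s|\le ar$,
\[
(\nabla_x^*W_r)(x_s)-\nabla_x^*\big(W_r(x_s)\big)=W_r(x_s)\cdot\Delta_s+\operatorname{tr}\big(\nabla W_r(x_s)(\partial_xx_s-I)\big).
\]
By \eqref{eq:jac} and \eqref{eq:mom3}, this has $L^p$ norm $\la r\sqrt d+r^2d\le2/r$. Multiplying by $h\tau/r\la hr$ completes the proof.
\end{proof}

\section{Proof of the energy error bound}\label{app:energy}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
\emph{Step 1: good initial states.} By \eqref{eq:jac} and $\int s\,\sigma(\D s)=0$,
\[
\nabla g_r=\big((h/r)\,\sigma_r[\nabla U],\ 0\big)+O(a^2hrR).
\]
When $R\la h^{-3/2}$, these errors summed over $m\le n$ steps are $\la mh\cdot rh^{-3/2}\le\sqrt{mh}/r$. Apply Theorem~\ref{thm:vec} to $\nabla U$ and to each $W_r/3$, and apply Markov's inequality to the bounds of Lemma~\ref{lem:local}. We obtain $B=p^C$ and a set $\cG$, with $\Pp(\cG^c)\le h^{-C}e^{-p}$, on which for all $r\in\cS$ and $m\le n$
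\begin{gather}
|\Gamma|,\ |\Gamma\circ\Psi|,\ |g_r|\le B\sqrt h,\qquad|\rho|,\ |g_r-\nabla_x^*u_r|\le Bh,\label{eq:G1}\\
\Big|\sum_{l<m}u_r(Z_l)\Big|\le Br\sqrt{mh},\qquad\Big|\sum_{l<m}(\nabla g_r)(Z_l)\Big|\le\frac Br\sqrt{mh}.\label{eq:G2}
\end{gather}

\emph{Step 2: the induction.} Let $A=C_*\sqrt p\,B$, where the absolute constant $C_*\ge1$ is chosen in Step 4. Put $S^r_{jk}=\sum_{l=j}^{k-1}g_r(Z_l)$. Let $\cG_m$ be the event that $Z_l\in\cG$ for all $l<m$ and that
\[
|S^r_{jk}|\le A\sqrt{(k-j)h}\qquad\text{for all }r\in\cS,\ 0\le j<k\le m .
\]
Write $\delta_m=\Pp(\cG_m^c)$. By \eqref{eq:G1}, $\cG_1=\cG$. We claim that
\begin{equation}\label{eq:rec}
\delta_{m'}\le h^{-C}(\delta_m+e^{-p})\qquad\text{for }m<m'\le\min\{2m,n\}.
\end{equation}
Let $\cG'=\cG_m\cap\{Z_m\in\cG_{m'-m}\}$. On $\cG'$ we have $Z_l\in\cG$ for $l<m'$. By the triangle inequality and \eqref{eq:decomp}, for $j<k\le m'$,
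\begin{equation}\label{eq:apriori}
|S^r_{jk}|\le2A\sqrt{(k-j)h},\qquad|\ell_k-\ell_j|\le A'\sqrt{(k-j)h},\qquad A':=2JA+3B .
\end{equation}
The same bounds hold on $\cG_m$ for $k\le m$. Since $JA'\la1$, Assumption (S) makes $JA'\sqrt T$ as small as we wish. In particular $|\ell_k|\le1$ in both cases, and \eqref{eq:rev} gives $\Pp(\cG'^c)\le(1+e)\delta_m$. To prove \eqref{eq:rec} we must improve $2A$ to $A$.

\emph{Step 3: integration by parts.} Fix $r$ and $j<k\le m'$. Put $S=S^r_{jk}$, $t=(k-j)h$, $s_*=A\sqrt t$ and
\[
\tilde S=\sum_{l=j}^{k-1}e^{-\ell_l}(\nabla_x^*u_r)(Z_l),\qquad Y=\sum_{l=j}^{k-1}e^{-\ell_l}(\mathrm D\Psi^l)^{-1}\binom{u_r(Z_l)}0 .
\]
Let $\chi(s)=\exp\big(2p\min\{s/s_*-1,0\}\big)$. In the $l$-th term of $\E[\chi(S)\tilde S]$, change variables to $Z_l$ by \eqref{eq:rev}, integrate by parts, and change back. This gives
\begin{equation}\label{eq:stein}
\E\big[\chi(S)\tilde S-\chi'(S)\,Y\cdot\nabla S\big]=0 .
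\end{equation}

We estimate the integrand on $\cG'$ by a discrete form of Young's integration bound. Suppose that matrices $M_l$ and vectors $y_l$ satisfy $|M_{i'}-M_i|_{\rm op}\le CA'\sqrt{(i'-i)h}$ and $|\sum_{l=i}^{i'-1}y_l|\le y\sqrt{(i'-i)h}$ for all $0\le i<i'\le m'$. Then
\begin{equation}\label{eq:young}
\Big|\sum_{l=j}^{k-1}(M_l-M_0)y_l\Big|\le CJA'\sqrt T\;y\sqrt t .
\end{equation}
Indeed, the part $(M_j-M_0)\sum y_l$ obeys this bound. The rest, $E_{jk}=\sum_{l=j}^{k-1}(M_l-M_j)y_l$, satisfies $E_{jk}=E_{ji}+E_{ik}+(M_i-M_j)\sum_{l=i}^{k-1}y_l$ and vanishes on intervals of length one. Repeated bisection has at most $J$ generations, and each contributes at most $CA'yt$.

By \eqref{eq:G2} at the starting points $Z_i$, and by \eqref{eq:apriori}, we may apply \eqref{eq:young} to the three pairs
\[
\big(e^{-\ell_l},\ g_r(Z_l)\big),\qquad\big(e^{-\ell_l}(\mathrm D\Psi^l)^{-1},\ (u_r(Z_l),0)\big),\qquad\big((\mathrm D\Psi^l)^\top,\ (\nabla g_r)(Z_l)\big).
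\]
In each pair $M_0$ is the identity. Using also \eqref{eq:G1}, we find on $\cG'$
\[
|\tilde S-S|\le CJA'\sqrt T\,s_*+eBt\le\frac{s_*}8,\qquad|Y|\le2Br\sqrt t,\qquad|\nabla S|\le\frac{2B}r\sqrt t .
\]

\emph{Step 4: the tail bound.} We have $0\le\chi'\le(2p/s_*)\chi$. With $C_*=8$, $(2p/s_*)\cdot4B^2t=s_*/8$. So on $\cG'$ the integrand in \eqref{eq:stein} is at least $\chi(S)(S-s_*/4)$. Since $S\ge-2s_*$ there, this is at least
\[
\tfrac34s_*1_{\{S\ge s_*\}}-3s_*e^{-p}.
\]
Off $\cG'$, the definitions of $g_r$ and $u_r$ bound the absolute value of the integrand by $h^{-C}(1+R^4)\sum_le^{-\ell_l}$. Consider the probability measure $\mu_l=e^{-\ell_l}\mu$. By \eqref{eq:rev},
\[
\mu_l(\cG'^c)\le e\,\Pp(\cG'^c)+\Pp(\ell_l>1)\le C\delta_m .
\]
Under $\mu_l$ we have $Z_l\sim\mu$, and $R\le CR(Z_l)$. So \eqref{eq:mom} with $q=p+4$ gives $\int_{\{R>h^{-3}\}}R^4\,\D\mu_l\le h^{-C}e^{-p}$. The complement of $\cG'$ therefore contributes at most $h^{-C}(\delta_m+e^{-p})$ in absolute value to \eqref{eq:stein}. As $s_*\ge\sqrt h$,
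\[
\Pp(\cG'\cap\{S\ge s_*\})\le h^{-C}(\delta_m+e^{-p}).
\]
The same argument applies to $-S$. A union bound over $r$, $j$ and $k$ proves \eqref{eq:rec}.

At most $J$ applications of \eqref{eq:rec} give $\delta_n\le h^{-CJ}e^{-p}\le e^{-p/2}$, because $p\ge C_0\log^2(1/h)$. On $\cG_n$ we have $|\ell_n|\le A'\sqrt T\le p^C\sqrt T$.
\end{proof}

\section{Proofs for the mixing time upper bound}\label{app:mix}

\begin{proof}[Proof of Theorem~\ref{thm:wpi}]
Let $\|f\|_\infty\le1$. By Theorem~\ref{thm:energy}, the event $\Omega=\{|\ell_n|\le\eta\}$, with $\eta=p^C\sqrt T$, has probability at least $1-\delta$, where $\delta=e^{-p/2}$. By (S), $\eta\sqrt p$ is as small as we wish, so $\alpha\ge1-\eta\ge\frac23$ on $\Omega$. Set $t_0=\sqrt\delta$ and $t_1=c_1T^2$ for a small absolute constant $c_1$. Assumption (S) gives $t_0<t_1$. Write
\[
f_t=P_tf,\qquad\Delta_t=f_t(x)-f_t(X_n),\qquad E(t)=\cE(f_t).
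\]
Then $|\Delta_t|\le2$, and $|\nabla f_t|\le C/\sqrt t$ by \eqref{eq:be}. The involution underlying \eqref{eq:rev} preserves the measure $\alpha\mu$ and exchanges $x$ and $X_n$. Hence
\[
-\tfrac12E'(t)=\E[\alpha\Delta_t\,\Lambda f_t(x)].
\]
Let $\partial=\nabla_x-T^{-1}\nabla_v$. For $\varphi=\varphi(x,v)$, integration by parts in $x$ and then in $v$ gives
\begin{equation}\label{eq:ibp}
\E[\varphi\,\Lambda f_t]=\E[\partial\varphi\cdot\nabla f_t]+T^{-1}\E[\varphi\;v\cdot\nabla f_t].
\end{equation}
By \eqref{eq:jac}, the endpoint barely moves in the direction $\partial$. More precisely, $\partial\Delta_t=\nabla f_t(x)-\Theta\nabla f_t(X_n)$ with $|\Theta|_{\rm op}\le CT^2\le\frac18$.

\emph{Times $t\le t_0$.} Take $\varphi=\alpha\Delta_t$ in \eqref{eq:ibp}. We have $|\partial\alpha|\le CR/T$, and $\E[\alpha|\nabla f_t(X_n)|^2]=\E[\alpha|\nabla f_t(x)|^2]$ by symmetry. With $b(x)=\Pp(\Omega^c\mid x)$, it follows that
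\begin{equation}\label{eq:short}
-\tfrac12E'(t)\ge\tfrac78\E[\alpha|\nabla f_t|^2]-\frac{C\sqrt d}{T\sqrt t}\ge\tfrac12\|\nabla f_t\|^2-\ip b{|\nabla f_t|^2}-\frac{C\sqrt d}{T\sqrt t}.
\end{equation}
To integrate the middle term, let $(\xi_u)$ be the stationary diffusion with semigroup $P_u$. The martingale $f_{t_0-u}(\xi_u)$ is bounded by $1$. By the Burkholder--Davis--Gundy inequality, its quadratic variation $\mathcal Q=2\int_0^{t_0}|\nabla f_{t_0-u}(\xi_u)|^2\D u$ has second moment at most $C$. By \eqref{eq:be}, $|\nabla f_{2t}|^2\le CP_t|\nabla f_t|^2$. Therefore
\[
\int_0^{t_0}\ip b{|\nabla f_t|^2}\,\D t\le C\int_0^{t_0}\ip{P_tb}{|\nabla f_t|^2}\,\D t=\frac C2\,\E[b(\xi_{t_0})\mathcal Q]\le C\|b\|\le C\sqrt\delta .
\]

\emph{Times $t_0\le t\le t_1$.} Now replace $\alpha$ by $1$ before integrating by parts. Splitting according to $\Omega$, and using \eqref{eq:rev} for the last bound,
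\[
\|(1-\alpha)\Delta_t\|\le2\eta\sqrt{E(t)}+2\sqrt\delta,\qquad\|\Delta_t\|^2\le4E(t)+4\delta,\qquad\|\nabla f_t(X_n)\|^2\le2\|\nabla f_t\|^2+\frac{C\delta}t .
\]
Take $\varphi=\Delta_t$ in \eqref{eq:ibp} and note that $\|v\cdot\nabla f_t\|=\|\nabla f_t\|$. The Cauchy--Schwarz and Young inequalities give
\begin{equation}\label{eq:long}
-\tfrac12E'(t)\ge\tfrac12\|\nabla f_t\|^2-\frac C{T^2}\big(E(t)+\delta\big)-\frac{C\delta}t-2\big(\eta\sqrt{E(t)}+\sqrt\delta\big)\|\Lambda f_t\| .
\end{equation}

\emph{Conclusion.} Put $E_*=\sup_{t\le t_1}E(t)$ and $\mathcal I=\int_0^{t_1}\|\nabla f_t\|^2\D t\le\frac12$. Since $\frac{\D}{\D t}\|\nabla f_t\|^2=-2\|\Lambda f_t\|^2$, we have $\int_0^{t_1}t\|\Lambda f_t\|^2\D t\le\mathcal I/2$. Hence $\int_{t_0}^{t_1}\|\Lambda f_t\|\,\D t\le\sqrt{p\,\mathcal I}$. Integrating \eqref{eq:short} and \eqref{eq:long} from $0$ to any $t\le t_1$ gives
\[
E_*+\mathcal I\le2\cE(f)+Cc_1E_*+C\eta\sqrt p\,\sqrt{E_*\mathcal I}+C\sqrt d\,T^{-1}\delta^{1/4}.
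\]
For small $c_1$, the two middle terms are absorbed on the left. By (S), $\sqrt d\,T^{-1}\delta^{1/4}\le h^{-3}e^{-p/8}\le e^{-p/10}$. Thus $\mathcal I\le C(\cE(f)+e^{-p/10})$. Finally, (PI) gives
\[
2\mathcal I=\|f\|^2-\|P_{t_1}f\|^2\ge(1-e^{-2t_1/\kappa})\Var_\pi f\ge\frac{t_1}\kappa\Var_\pi f.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The parameters satisfy $d^{1/3}\le1/h\le d^{1/3}+p^{C_0}$, so (S) holds when $C$ is large. Let $f_k=\D(\nu K^k)/\D\pi$. By reversibility, $f_{k+1}=Kf_k$ and $0\le f_k\le M$. The spectrum of $K$ lies in $[0,1]$, so Theorem~\ref{thm:wpi} gives
\[
\Var_\pi f_{k+1}\le\Var_\pi f_k-\tfrac12\cE(f_k)\le\Big(1-\frac{cT^2}\kappa\Big)\Var_\pi f_k+M^2e^{-p/10}.
\]
Therefore
\[
\chi^2(\nu K^N\,\|\,\pi)\le Me^{-cNT^2/\kappa}+c^{-1}\kappa\,p^{2C_0}M^2e^{-p/10}.
\]
For the stated $N$ and $p$, each term is at most $\varepsilon^2/2$.
\end{proof}

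\section{Proof of the lower bound}\label{app:lower}

\subsection{A one-dimensional potential with large energy error}

\begin{lemma}\label{lem:1d}
Let $h\le2$ and $nh\le2\pi$. There is a smooth $u:\R\to\R$ with $\kappa_0^{-1}\le u''\le1$ whose energy error satisfies $\E e^{-\ell_n/2}\le1-ch^4n$ under its Gibbs measure.
\end{lemma}

\begin{proof}
Let $\lambda$, $\gamma$ and $b\le\lambda^2/2$ be small positive absolute constants. Until they are fixed below, $c$ and $C$ do not depend on them. Put $\zeta=\gamma h$ and $w(x)=b\zeta^2\cos(x/\zeta)$. We show that one of $\bar u=\lambda^2x^2/2$ and $u=\bar u+w$ works, with $\kappa_0=2/\lambda^2$. Bars denote quantities for $\bar u$, and norms are first taken under its Gibbs measure.

Leapfrog for $\bar u$ conserves $\frac12v^2+\frac12\lambda^2(1-h^2\lambda^2/4)x^2$. A step for $u$ is a step for $\bar u$ between two half kicks by $w'$. With $c_0=c_n=\frac12$ and $c_k=1$ otherwise, this gives
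\begin{equation}\label{eq:1d}
\ell_n=bh\zeta\sum_{k=0}^nc_kV_k\sin(X_k/\zeta)+\Big[w-\frac{h^2}8(w')^2+\frac{h^2\lambda^4}8x^2\Big]_{X_0}^{X_n}.
\end{equation}
For $\theta=2\arcsin(h\lambda/2)$, the unperturbed trajectory is
\[
\bar X_k=x\cos k\theta+hv\,\frac{\sin k\theta}{\sin\theta},\qquad\bar V_k=v\cos k\theta-x\,\frac{\sin\theta\,\sin k\theta}h .
\]
For small $\lambda$ we have $n\theta\le1$, and so $\frac14\le\E\bar V_k^2\le C$. The variable $(\bar X_j-\bar X_k)/\zeta$ has standard deviation at least $|j-k|/(2\gamma)$, as its coefficient of $v$ shows. The variable $(\bar X_j+\bar X_k)/\zeta$ has standard deviation at least $1/(\lambda\zeta)\ge n/\gamma$, as its coefficient of $x$ shows. If $\xi$ is either variable and $s>0$ is its standard deviation, Gaussian integration gives
\[
|\E[\bar V_j\bar V_ke^{i\xi}]|\le C(1+s^2)e^{-s^2/2}\le C/s^2 .
\]
Hence, for small $\gamma$, the sums $\Sigma_j=\sum_{k=j}^nc_k\bar V_ke^{i\bar X_k/\zeta}$ satisfy
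\[
\max_j\|\Sigma_j\|^2\le Cn,\qquad\|\operatorname{Im}\Sigma_0\|^2=\frac12\sum_kc_k^2\,\E\bar V_k^2+O(\gamma^2n)\ge cn .
\]

Since $|w'|\le b\zeta$, Gr\"onwall's inequality gives $|Z_k-\bar Z_k|\le Cb\zeta$. The phase difference $(X_k-\bar X_k)/\zeta$ therefore starts at zero and changes by at most $Cbh$ per step. Summation by parts yields
\[
\Big\|\sum_kc_kV_ke^{iX_k/\zeta}-\Sigma_0\Big\|\le Cnb\zeta+Cbh\sum_j\|\Sigma_j\|\le Cb\sqrt n .
\]
Because $\|\bar X_n\|\le C/\lambda$, the bracket in \eqref{eq:1d} differs from $\bar\ell_n$ by at most $Cbh\zeta(\gamma+b+\lambda^3)$ in $L^2$. Fixing $\lambda$, $\gamma$ and $b$ small enough, we obtain $\|\ell_n-\bar\ell_n\|\ge ch^2\sqrt n$.

The two Gibbs densities have bounded ratio. So for one of the two potentials, $\E\ell_n^2\ge ch^4n$ under its own Gibbs measure. By \eqref{eq:1d}, $|\ell_n|\le Ch^2n(1+|z|^2)$, and thus $\E\ell_n^4\le Ch^8n^4\le Ch^4n$. For a large absolute constant $K_0$,
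\[
\E\min\{\ell_n^2,K_0^2\}\ge\E\ell_n^2-K_0^{-2}\E\ell_n^4\ge ch^4n .
\]
Since $\E e^{-\ell_n}=1$, we conclude that $1-\E e^{-\ell_n/2}=\frac12\E(1-e^{-\ell_n/2})^2\ge ch^4n$.
\end{proof}

\subsection{From the energy error to the mixing time}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $T=nh$, and let $x^{(i)}$ denote the coordinates of $x$. We may assume $\kappa_0\ge16$, so that $d\ge2$.

\emph{Case 1: $h\le2$ and $T>2\pi$.} As $\lambda$ runs over $[\frac14,\frac34]$, the angle $2n\arcsin(h\lambda/2)$ increases by at least $T/2>\pi$. For some such $\lambda$ it is therefore a multiple of $\pi$. For $U=\lambda^2|x|^2/2$ we then have $X_n=\pm x$. The target conditioned on $|x^{(1)}|$ being below its median is $2$-warm, and it stays at total variation distance $\frac12$ forever.

In the remaining cases take
\[
U(x)=\frac{(x^{(1)})^2}{2\kappa}+\sum_{i=2}^du(x^{(i)}),\qquad g(x)=\sin\frac{x^{(1)}}{\sqrt\kappa},\qquad\nu=(1+g)\pi,
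\]
with $u$ specified below. Then $\pi(g)=0$ and $\|g\|^2=(1-e^{-2})/2>0.4$. By the spectral theorem,
\[
2\|\nu K^N-\pi\|_{\rm TV}\ge\ip g{K^Ng}\ge\|g\|^2-N\cE(g).
\]
So total variation at most $\frac1{10}$ requires $N\ge1/(5\cE(g))$. Let $\varrho$ be the value of $\E e^{-\ell_n/2}$ for the one-dimensional potential $u$. The corresponding value for the first coordinate is at most $1$. Since $\alpha\le e^{-\ell_n/2}$ and the coordinates are independent, $\cE(g)\le2\varrho^{d-1}$.

\emph{Case 2: $h>2$.} Take $u=x^2/2$. One leapfrog step is a matrix with determinant $1$, trace $-2\cosh\vartheta$ for some $\vartheta>0$, and upper right entry $h$. The upper right entry of its $n$-th power has modulus $h\sinh(n\vartheta)/\sinh\vartheta\ge2$, so the largest singular value $s$ of that power is at least $2$. A Gaussian integral gives $\varrho=2/(s+s^{-1})\le\frac45$. Hence $N\ge c(5/4)^d\ge c\kappa d^{1/3}$, because $\kappa\le e^{d/5}$ and $\log\frac54>\frac15$.

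\emph{Case 3: $h\le2$ and $T\le2\pi$.} Take $u$ from Lemma~\ref{lem:1d}, so that $N\ge ce^{cdh^4n}$. If $dh^4n\ge C\log(\kappa d)$ with $C$ large, the claim follows. Otherwise
\[
(hT)^3=h^4n\,T^2\le\frac{C\log(\kappa d)}d .
\]
The first coordinate moves by at most $CT(|v^{(1)}|+|x^{(1)}|/\kappa)$, which gives $\cE(g)\le CT^2/\kappa$. Therefore
\[
Nn\ge\frac{c\kappa n}{T^2}=\frac{c\kappa}{hT}\ge c\,\kappa\Big(\frac d{\log(\kappa d)}\Big)^{1/3}.\qedhere
\]
\end{proof}

\end{document}
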